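# Two-Side Projection Approach for Learning Observable Hidden Markov Models in Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that observable hidden Markov models can be learned in total variation from independent samples in polynomial time, with no condition on their transition matrices. Earlier polynomial-time methods need further nondegeneracy of the dynamics, and the best guarantee we know under observability alone is quasi-polynomial. Our method folds the law of a sequence into past-by-future matrices and projects them on both sides, as Choi and Kim (2024) do for volatility. The sieve on the future side is fixed, while the sieve on the past side is learned from a least-squares fit along the whole path. We call this the Two-side Adaptive Projection (TAP) procedure. Its guarantee holds for every distribution whose future is stably determined by known features. As further applications, TAP learns mixtures of $k$ binary product distributions in dimension $n$ in time $n^{O(k)}\tilde O(\varepsilon^{-4})$, improving the exponent $O(k^2)$. It learns mixtures of $k$ subcubes in time $n^{O(\log k)}\tilde O(\varepsilon^{-4})$ with no additional factor depending on $k$.

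## 1 Introduction

Estimating the law of a sequence driven by a hidden state is a basic task in statistics and learning theory. The general problem is believed to be intractable, because hidden Markov models (HMMs) can encode noisy parities (Kearns et al., 1994; Mossel and Roch, 2006). Several polynomial-time methods are available for nondegenerate models. They include eigenvector methods (Mossel and Roch, 2006; Anandkumar et al., 2012), the spectral method (Hsu et al., 2012), its reduced-rank version (Siddiqi et al., 2010), and tensor methods for overcomplete models (Sharan et al., 2017). Their guarantees combine two requirements. The first is *observability*: different laws of the hidden state must produce different laws of the next few symbols. The second concerns the dynamics, and usually takes the form of a lower bound on a singular value of the transition matrix or of a past–future moment matrix.

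The second requirement is statistically unnecessary. Observability alone gives polynomial sample complexity (Jin et al., 2020; Liu et al., 2022, 2023), but the corresponding estimators solve nonconvex problems. On the computational side, Golowich et al. (2022, 2023) proved that filters of observable models forget their past. For $k$ states, $m$ symbols, length $n$ and one-step observability constant $\gamma$, this gives the quasi-polynomial running time $m^{O(\gamma^{-4}\log(kn/\varepsilon))}$. Polynomial time is possible if the learner can sample continuations of prefixes of its choice (Kakade et al., 2023; Liu and Moitra, 2025). To our knowledge, it has remained open whether observability alone permits polynomial-time learning from ordinary samples. Ill-conditioning is also the main obstacle for mixtures of product distributions, where the best exponent we know is quadratic in the number of components (Feldman et al., 2008; Chen and Moitra, 2019).

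This paper answers the question affirmatively, including for models that are observable only through several consecutive symbols. We start from an idea of Choi and Kim (2024), which builds on Fan et al. (2016). They arrange a volatility process as a low-rank matrix, project its left side on covariates computed from the past and its right side on a fixed basis, and predict from the projections. We do the same with the matrix whose rows are pasts and whose columns are futures.

Two difficulties arise. This matrix has no eigengap, and errors from truncating its spectrum can be multiplied at every step of the sequence. In addition, suitable covariates of the past are unknown. We handle the first difficulty by fitting the whole path at once in a ridge-regularized norm, so that errors propagate only through the true dynamics. We handle the second by showing that the residuals of this fit are themselves the missing covariates. The resulting procedure, TAP, never estimates the hidden states.

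Section 2 describes the model and the procedure, and Section 3 states the general guarantee. Sections 4 and 5 apply it to HMMs and to mixtures. Section 6 concludes, and the Appendix contains all proofs.

## 2 Model Setup and Estimation Procedure

We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_F$ for the Euclidean, $\ell_1$ and Frobenius norms, and a prime for transposition. The total variation distance is $\mathrm{TV}(P,Q)=\|P-Q\|_1/2$. For a string $x$, we let $x_{i:j}=(x_i,\dots,x_j)$, which is empty if $i>j$. Concatenation is written $uv$. The notation $\tilde O$ hides powers of logarithms of the parameters. Running time counts arithmetic operations, square roots, random draws and evaluations of the given features.

### 2.1 A Model Setup

Let $P$ be a distribution on $\mathcal A^n$, where $|\mathcal A|=m\ge2$. For a shorter string $u$, let $P(u)$ be the probability that the sequence begins with $u$. We observe independent draws from $P$. The goal is a distribution $\hat Q$ that is close to $P$ and can be evaluated and sampled in polynomial time.

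For each cut $t=0,\dots,n$, we fold $P$ into the matrix
$$
\mathbf M_t=\big(P(uv)\big)_{u\in\mathcal A^t,\ v\in\mathcal A^{n-t}},
$$
and we denote its row space by $\mathcal R_t$. The elements of $\mathcal R_t$ are signed measures on futures. For an HMM with $k$ states, or a mixture of $k$ product distributions, $\mathbf M_t$ has rank at most $k$.

The right sieve consists of known functions $\psi_t:\mathcal A^{n-t}\to[-1,1]^J$ whose first coordinate is identically one. For example, $\psi_t$ may list the constant and the indicators of the next symbol. Let $\mathbf\Psi_t$ be the matrix with rows $\psi_t(v)'$.

To connect neighboring cuts, we extend the sieve. Put $d=(m+1)J$, and divide each $y\in\mathbb R^d$ into blocks of length $J$, denoted by $y[*]$ and $y[a]$, $a\in\mathcal A$. For $t<n$, define $\chi_t(v)\in\mathbb R^d$ by
$$
\chi_t(v)[*]=\psi_t(v),\qquad \chi_t(v)[a]=\mathbf 1\{v_1=a\}\,\psi_{t+1}(v_{2:n-t}).
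$$
Then $\|\chi_t(v)\|^2\le 2J\le d$. The projected row of the prefix $u\in\mathcal A^t$ is
$$
p_t(u)=\sum_v P(uv)\chi_t(v).
$$
For every $x\in\mathcal A^t$, every $1\le s\le t$ and every $a\in\mathcal A$, these vectors satisfy
$$
p_0(\emptyset)[*]_1=1,\qquad p_s(x_{1:s})[*]=p_{s-1}(x_{1:s-1})[x_s],\qquad p_t(x)[a]_1=P(xa). \tag{2.1}
$$
The first two identities are known linear constraints along the path. The third shows that an estimate of $p_t(x)$ gives a prediction of the next symbol.

### 2.2 Two-side Adaptive Projection

The procedure has three tuning parameters: a ridge level $\lambda$, a smoothing level $\alpha$ and a batch size $N_0$. It maintains positive definite $d\times d$ matrices $\mathbf\Sigma_0,\dots,\mathbf\Sigma_{n-1}$, all initially equal to $\lambda\mathbf I$. We write $\mathbf\Sigma_s=\mathbf\Gamma_s\mathbf\Gamma_s'$ for their Cholesky factorizations.

There are $n$ stages, indexed by $t=0,\dots,n-1$. Stage $t$ permanently defines $\hat Q(\cdot\mid x)$ for $x\in\mathcal A^t$. When it begins, the positive numbers $w_s=\hat Q(x_{1:s})$, $s\le t$, are therefore already defined, with $w_0=1$. The stage consists of the following steps.

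1. For $x\in\mathcal A^t$, let $(y_0,\dots,y_t)$ be the unique solution of
$$
\min_{y_0,\dots,y_t\in\mathbb R^d}\ \sum_{s=0}^t\frac{\|\mathbf\Gamma_s^{-1}y_s\|^2}{w_s^2}
\quad\text{subject to}\quad y_0[*]_1=1,\quad y_s[*]=y_{s-1}[x_s]\ \ (1\le s\le t). \tag{2.2}
$$
Denote the minimum by $c(x)^2$, where $c(x)>0$.

2. Define the normalized residuals and the left sieve by
$$
z_s(x)=\frac{\mathbf\Gamma_s^{-1}y_s}{w_s\,c(x)},\qquad \phi_s(u)=E\big[z_s(u\tilde X)\big],\quad u\in\mathcal A^s,
$$
where $\tilde X\in\mathcal A^{t-s}$ is a continuation of $u$ drawn from $\hat Q$. Note that $\|z_s(x)\|\le1$.

3. The two-side projection of $\mathbf M_s$ is the $d\times d$ matrix
$$
\mathbf B_s=\sum_{u,v}\chi_s(v)\,P(uv)\,\phi_s(u)'=\sum_u p_s(u)\phi_s(u)'. \tag{2.3}
$$
To estimate it, take $N_0$ fresh samples $X^{(i)}$. For each $i$ and each $s\le t$, simulate a continuation $\tilde X^{(i,s)}$ of $X^{(i)}_{1:s}$ from $\hat Q$, using new randomness. Set
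$$
\hat{\mathbf B}_s=\frac1{N_0}\sum_{i=1}^{N_0}\chi_s\big(X^{(i)}_{s+1:n}\big)\,z_s\big(X^{(i)}_{1:s}\tilde X^{(i,s)}\big)'.
$$

4. For each $s\le t$ with $\|\mathbf\Gamma_s^{-1}\hat{\mathbf B}_s\|_F>1$, replace $\mathbf\Sigma_s$ by $\mathbf\Sigma_s+\hat{\mathbf B}_s\hat{\mathbf B}_s'$. If any matrix changed, return to Step 1.

5. Otherwise, store a copy of the current matrices for this stage. With the corresponding solution of (2.2), put $q_a(x)=\max\{y_t[a]_1,0\}$ and define
$$
\hat Q(a\mid x)=(1-\alpha)\frac{q_a(x)}{\sum_b q_b(x)}+\frac{\alpha}{m}.
$$
The fraction is read as $1/m$ if its denominator vanishes.

Steps 1, 2 and 5 define functions of $x$, which are evaluated only at the strings where they are needed. We call one pass through Steps 1–4 a round. The output consists of the stored matrices. Evaluating or sampling $\hat Q$ requires $n$ least-squares problems with at most $nd$ unknowns each.

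**Remark 2.1.** Several ingredients have predecessors. Describing a prefix by moments of its future is the idea of observable operators and predictive states (Jaeger, 2000; Littman et al., 2001). Hefny et al. (2015) used features of the past as instruments. Propagating errors through the true operators is central to Jin et al. (2020) and Liu et al. (2022). Golowich, Liu and Shetty (2025) control error growth with a program over the whole prefix, in a different model with logit queries. The determinant argument that bounds the number of updates is standard in linear bandits (Abbasi-Yadkori et al., 2011). The new ingredient is the left sieve of Step 2, together with the exact identity (3.2) below.

In short, $\mathbf\Sigma_s$ is a regularized Gram matrix of two-side projections of $\mathbf M_s$. It records the directions in which the data have shown the projected rows to vary. If these directions are insufficient to fit typical paths, the residuals expose a new direction, and Step 4 adds it.

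### 2.3 Choice of Tuning Parameters

Fix an accuracy $\varepsilon\in(0,1)$ and a failure probability $\beta\in(0,1)$. Let $\kappa\ge1$ be any known constant for which Assumption 3.1 below holds. We choose
$$
\alpha=\frac{\varepsilon}{2n},\qquad \lambda=\frac{\varepsilon^4}{2^9n^8\kappa^2d^3},\qquad
N_0=\Big\lceil \frac{6dU}{\lambda}\log\frac{3n^2(U+1)}{\beta}\Big\rceil, \tag{2.4}
$$
where $U=\lceil4d\log_2(2d/\lambda)\rceil$. The rank of $\mathbf M_t$ is not needed.

## 3 Non-Asymptotic Properties

Our analysis uses one assumption.

**Assumption 3.1.** For every $1\le t<n$ and every $\mu\in\mathcal R_t$,
$$
\|\mu\|_1\le\kappa\,\|\mathbf\Psi_t'\mu\|.
$$

Assumption 3.1 says that a combination of rows cannot be large while its sieve moments are small. It involves only the row space of $\mathbf M_t$. The nonzero singular values of $\mathbf M_t$ may be arbitrarily small and need not be separated. No features of the past are assumed to be known, and $P$ need not have a latent-variable representation.

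The following proposition describes the path fit at the end of each stage.

**Proposition 3.1.** *Suppose that Assumption 3.1 holds and that the parameters are given by (2.4).*

*(i) The procedure always stops within $n(U+1)$ rounds in total.*

*With probability at least $1-\beta$, the following statements also hold at the end of every stage $t$.*

*(ii) $\sum_{x\in\mathcal A^t}\hat Q(x)\,c(x)\le 2n\sqrt d$.*

*(iii) There is a nonnegative function $\nu_t$ on $\mathcal A^t$ with $\sum_x\nu_t(x)\le2n\kappa d$ such that*
$$
\sum_{a\in\mathcal A}|q_a(x)-P(xa)|\le\sqrt{2\lambda}\;c(x)\,\nu_t(x)\qquad\text{for all }x\in\mathcal A^t. \tag{3.1}
$$

**Remark 3.1.** Part (ii) comes from the identity
$$
\sum_{x\in\mathcal A^t}\hat Q(x)\,c(x)=\sum_{s=0}^t\operatorname{tr}\big(\mathbf\Gamma_s^{-1}\mathbf B_s\big), \tag{3.2}
$$
which holds in every round. The left side is an average under the fitted model, whereas the right side consists of moments of the true distribution. The weights $w_s$ make this change of measure exact, however far $\hat Q$ is from $P$. Likewise, the bound on $\nu_t$ in part (iii) does not involve the accuracy of earlier stages. For these two reasons, errors add over the stages and are never multiplied.

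We now state the main result.

**Theorem 3.1.** *Suppose that Assumption 3.1 holds and that the parameters are given by (2.4). Then TAP uses at most*
$$
N=\tilde O\big(n^9d^6\kappa^2\varepsilon^{-4}\big)
$$
*samples and $O(Nn^5d^3)$ operations. With probability at least $1-\beta$,*
$$
\mathrm{TV}(P,\hat Q)\le\varepsilon\qquad\text{and}\qquad \mathrm{KL}(P\,\|\,\hat Q)\le\varepsilon\big(1+n\log(2nm/\varepsilon)\big).
$$

Theorem 3.1 reduces efficient learning to finding a sieve for the future. The data enter only through the entries of (2.3), which are expectations of functions bounded by one. Hence TAP can also be run with statistical queries of tolerance $\sqrt{\lambda/U}/d$, after projecting each estimate on the Frobenius ball of radius $\sqrt d$.

## 4 Application to Hidden Markov Models

Let $H_1,\dots,H_n$ be a Markov chain on $k$ states. Given this chain, the symbols $X_t$ are independent, and the law of $X_t$ depends only on $H_t$. The transition and emission matrices may vary with $t$.

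For a window length $\ell\ge1$, let $\mathbf O_t$ be the $m^\ell\times k$ matrix whose $j$th column is the law of $X_{t:t+\ell-1}$ given $H_t=j$. For $0<\gamma\le1$, the model is *$(\ell,\gamma)$-observable* if
$$
\|\mathbf O_t(b-b^*)\|_1\ge\gamma\|b-b^*\|_1 \tag{4.1}
$$
for all $t\le n-\ell$ and all probability vectors $b,b^*$. For $\ell=1$, this is the condition of Golowich et al. (2022, 2023). For $\ell>1$, it is the multi-step revealing condition of Liu et al. (2022), stated in the $\ell_1$ norm, and it allows more states than symbols.

**Theorem 4.1.** *Every $(\ell,\gamma)$-observable HMM can be learned to total variation error $\varepsilon$, with probability at least $1-\beta$, from*
$$
\tilde O\big(n^9m^{7\ell+6}\gamma^{-2}\varepsilon^{-4}\big)
$$
*independent sequences and in time $\mathrm{poly}(n,m^\ell,1/\gamma,1/\varepsilon,\log(1/\beta))$.*

The transition matrices in Theorem 4.1 are arbitrary. They may be singular or nearly singular, the chain need not mix, and states may have arbitrarily small probability. For fixed $\ell$, the running time is polynomial in all remaining parameters.

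Exponential dependence on $\ell$ is to be expected, since (4.1) is vacuous for $\ell=n$ and the class then contains noisy parities. Golowich et al. (2023) showed that *planning* in observable controlled models requires quasi-polynomial time under the exponential time hypothesis. Theorem 4.1 shows that this barrier does not extend to learning an uncontrolled model.

## 5 Application to Mixtures of Product Distributions

We next consider $P=\sum_{j=1}^k\omega_j\,P_{j,1}\otimes\cdots\otimes P_{j,n}$ with $k\ge2$. The weights and marginals are arbitrary, and no separation between components is imposed. A *mixture of subcubes* is the binary case in which every marginal has mean $0$, $1/2$ or $1$.

The appropriate right sieve consists of low-order marginals. For a signed measure $\mu$, let $\mu_I$ be its marginal on the set of coordinates $I$, so that $\mu_\emptyset$ is its total mass.

**Proposition 5.1.** *Let $\mu$ be a real linear combination of $k$ product distributions. Suppose that, in each coordinate, these distributions have at most $g$ distinct marginals. If $r\ge0$ is an integer with $k\le r+1$ or $k(1-1/g)^r<2$, then*
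$$
\|\mu\|_1\le2^r\sum_{|I|\le r}\|\mu_I\|_1 .
$$

Chen and Moitra (2019) showed that moments of order $O(k)$ identify such mixtures, and that order $O(\log k)$ suffices for subcubes. Proposition 5.1 is a linear stability version of these facts with constant $2^r$. Its proof removes a fixed fraction of the components at each step, as in the partial identification argument of Wigderson and Yehudayoff (2016).

**Theorem 5.1.** *Suppose that the $k$ components have at most $g$ distinct marginals in each coordinate, and let $r=\min\{k-1,\lceil g\log k\rceil\}$. Then $P$ can be learned to total variation error $\varepsilon$, with probability at least $1-\beta$, with sample size and running time $(nm)^{O(r)}\tilde O(\varepsilon^{-4})$. In particular, the running time is*

*(i) $(nm)^{O(k)}\tilde O(\varepsilon^{-4})$ for arbitrary mixtures of $k$ product distributions;*

*(ii) $n^{O(\log k)}\tilde O(\varepsilon^{-4})$ for mixtures of $k$ subcubes.*

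For binary products, Feldman et al. (2008) obtained time $(n/\varepsilon)^{O(k^3)}$. Chen and Moitra (2019) improved this to $(n/\varepsilon)^{O(k^2)}$, up to a factor depending on $k$. Part (i) makes the exponent of $n$ linear in $k$ and the exponent of $1/\varepsilon$ an absolute constant.

For subcubes, Chen and Moitra (2019) obtained $n^{O(\log k)}\mathrm{poly}(1/\varepsilon)$ times a factor exponential in a power of $k$. Part (ii) removes that factor, so the running time is quasi-polynomial even when $k$ is polynomial in $n$. Their methods do have two advantages: they output mixtures, and their subcube algorithm uses fewer samples for fixed $k$.

**Remark 5.1.** When $\log k\le\sqrt n$, the exponent in part (ii) is optimal for statistical query algorithms up to a constant, by the standard parity argument (Blum et al., 1994). Let $h=\lfloor\log_2k\rfloor+1$. For $|I|=h$, the uniform distribution on strings with even parity on $I$ is a mixture of at most $k$ subcubes. These distributions are at pairwise distance $1/2$. By Parseval's identity, a query of tolerance $\tau$ distinguishes at most $\tau^{-2}$ of them from the uniform distribution. Learning to error below $1/4$ thus requires $\Omega\big(\tau^2\binom nh\big)$ queries.

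## 6 Conclusion

We have shown that a stable sieve for the future is enough for polynomial-time learning of a sequence distribution from independent samples. In particular, observable HMMs are efficiently learnable without assumptions on their dynamics. The same procedure improves the running time for mixtures of product distributions and attains the optimal statistical query exponent for mixtures of subcubes.

Some questions remain. TAP is improper: it returns an evaluator and a sampler, not the parameters of an HMM or a mixture. Its polynomial exponents are large, its sample size scales as $\varepsilon^{-4}$ rather than $\varepsilon^{-2}$, and we have not tested it numerically. For general product mixtures, we do not close the gap between our exponent $O(k)$ and the statistical query lower bound $\Omega(\sqrt k)$ of Chen and Moitra (2019).

## Appendix A Proofs

### A.1 Proof of Proposition 3.1

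**Part (i).** Each $\hat{\mathbf B}_s$ is an average of matrices of Frobenius norm at most $\sqrt d$, so $\|\hat{\mathbf B}_s\|_F^2\le d$. An update multiplies $\det\mathbf\Sigma_s$ by
$$
\det\big(\mathbf I+(\mathbf\Gamma_s^{-1}\hat{\mathbf B}_s)(\mathbf\Gamma_s^{-1}\hat{\mathbf B}_s)'\big)\ge1+\|\mathbf\Gamma_s^{-1}\hat{\mathbf B}_s\|_F^2>2 .
$$
Suppose that some $\mathbf\Sigma_s$ has been updated $U$ times. Its trace is then at most $d(\lambda+U)$, and the arithmetic–geometric mean inequality gives
$$
2^U<\lambda^{-d}\det\mathbf\Sigma_s\le(1+U/\lambda)^d .
$$
Put $\xi=2d/\lambda\ge2$. Since $U\le4d\xi$, we have $1+U/\lambda\le1+2\xi^2\le\xi^4$. Hence $(1+U/\lambda)^d\le\xi^{4d}\le2^U$, a contradiction.

Each matrix is therefore updated fewer than $U$ times over all stages. Every round either updates a matrix or ends a stage, which proves (i).

**The sampling event.** Condition on everything before a given round. Given $X^{(i)}_{1:s}$, the simulated continuation is independent of $X^{(i)}_{s+1:n}$. Thus $\hat{\mathbf B}_s$ is an average of $N_0$ independent matrices with mean $\mathbf B_s$ and Frobenius norm at most $\sqrt d$.

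It follows that $E\|\hat{\mathbf B}_s-\mathbf B_s\|_F\le\sqrt{d/N_0}$. Changing one summand changes this norm by at most $2\sqrt d/N_0$. By the bounded differences inequality, with probability at least $1-e^{-L}$,
$$
\|\hat{\mathbf B}_s-\mathbf B_s\|_F\le\sqrt{d/N_0}\,\big(1+\sqrt{2L}\big).
$$
Take $L=\log(3n^2(U+1)/\beta)\ge1$, so that $(1+\sqrt{2L})^2\le6L$. By (i), at most $n^2(U+1)$ matrices are estimated. With probability at least $1-\beta$, all of them therefore satisfy
$$
\|\hat{\mathbf B}_s-\mathbf B_s\|_F\le\sqrt{\lambda/U}. \tag{A.1}
$$
We work on this event from now on.

**Part (ii).** Fix a round of stage $t$ and a string $x\in\mathcal A^t$. Problem (2.2) asks for the point of least norm in an affine set, for the inner product
$$
\langle y,\tilde y\rangle=\sum_{s=0}^t w_s^{-2}(\mathbf\Gamma_s^{-1}y_s)'(\mathbf\Gamma_s^{-1}\tilde y_s).
$$
By (2.1), the true path $p=(p_s(x_{1:s}))_{s\le t}$ belongs to this set, even if $P(x)=0$. Hence the minimizer satisfies $\langle y,p\rangle=\langle y,y\rangle=c(x)^2$. Dividing by $c(x)$ gives
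$$
c(x)=\sum_{s=0}^t\frac{z_s(x)'\,\mathbf\Gamma_s^{-1}p_s(x_{1:s})}{\hat Q(x_{1:s})}.
$$
Multiply by $\hat Q(x)$ and sum over $x$. In the $s$th term, fix $u=x_{1:s}$. The ratio $\hat Q(x)/\hat Q(u)$ is the conditional law of the continuation, so summing over $x_{s+1:t}$ replaces $z_s(x)$ by $\phi_s(u)$. Therefore
$$
\sum_x\hat Q(x)c(x)=\sum_{s=0}^t\sum_{u\in\mathcal A^s}\phi_s(u)'\mathbf\Gamma_s^{-1}p_s(u)=\sum_{s=0}^t\operatorname{tr}(\mathbf\Gamma_s^{-1}\mathbf B_s),
$$
which is (3.2).

In the last round of the stage, $\|\mathbf\Gamma_s^{-1}\hat{\mathbf B}_s\|_F\le1$ for all $s\le t$. Since $\mathbf\Sigma_s\succeq\lambda\mathbf I$, (A.1) gives $\|\mathbf\Gamma_s^{-1}\mathbf B_s\|_F\le2$. Each of the at most $n$ traces is thus at most $2\sqrt d$, which proves (ii).

**Part (iii).** We divide the argument into four steps.

*Step 1: the fitted vectors are close to the true subspaces.* Define
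$$
\mathcal V_s=\Big\{\sum_v\mu(v)\chi_s(v):\mu\in\mathcal R_s\Big\}=\operatorname{span}\{p_s(u):u\in\mathcal A^s\}.
$$
By (2.3), the columns of $\mathbf B_s$ lie in $\mathcal V_s$ in every round of every stage. Let $f$ be a unit vector orthogonal to $\mathcal V_s$. Summing over the updates of $\mathbf\Sigma_s$ and using (A.1), we get
$$
\|\mathbf\Gamma_s'f\|^2=f'\mathbf\Sigma_sf=\lambda+\sum_{\text{updates}}\|(\hat{\mathbf B}_s-\mathbf B_s)'f\|^2\le2\lambda .
$$
Fix $x\in\mathcal A^t$, and decompose the solution of (2.2) as $y_s=\pi_s+e_s$, with $\pi_s\in\mathcal V_s$ and $e_s\perp\mathcal V_s$. Since $|f'y_s|\le\|\mathbf\Gamma_s'f\|\,\|\mathbf\Gamma_s^{-1}y_s\|$ for every such $f$,
$$
\|e_s\|\le\sqrt{2\lambda}\;w_s\,c(x). \tag{A.2}
$$

*Step 2: reconstruction maps.* For $1\le s<n$, Assumption 3.1 shows that $\mathbf\Psi_s'$ is injective on $\mathcal R_s$. Let $\mathbf R_s$ be the orthogonal projection of $\mathbb R^J$ on $\mathbf\Psi_s'\mathcal R_s$, followed by the inverse of this injection. Then
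$$
\mathbf R_s\mathbf\Psi_s'\mu=\mu\quad(\mu\in\mathcal R_s),\qquad \|\mathbf R_sf\|_1\le\kappa\|f\|\quad(f\in\mathbb R^J).
$$
For $s=0$, define $\mathbf R_0f=f_1P$.

Let $\rho_s(v)$ be the Euclidean norm of the row of $\mathbf R_s$ indexed by $v$. Each of the $J$ columns of $\mathbf R_s$ has $\ell_1$ norm at most $\kappa$. Hence
$$
\sum_v\rho_s(v)\le\kappa J. \tag{A.3}
$$
These maps depend only on $P$ and the sieve, and the procedure does not use them.

*Step 3: telescoping.* Choose $\mu_s\in\mathcal R_s$ with $\sum_v\mu_s(v)\chi_s(v)=\pi_s$. For $s\ge1$, the section $v\mapsto\mu_{s-1}(x_sv)$ is a combination of rows of $\mathbf M_s$, so it belongs to $\mathcal R_s$. Its $\psi_s$-moments are $\pi_{s-1}[x_s]$, while those of $\mu_s$ are $\pi_s[*]$. The constraint $y_s[*]=y_{s-1}[x_s]$ now gives
$$
\mu_{s-1}(x_s\,\cdot)-\mu_s=\mathbf R_s\big(\pi_{s-1}[x_s]-\pi_s[*]\big)=\mathbf R_s\big(e_s[*]-e_{s-1}[x_s]\big).
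$$
The measure $\mu_0$ is a multiple of $P$, with total mass $\pi_0[*]_1=1-e_0[*]_1$. Thus $P-\mu_0=\mathbf R_0e_0[*]$.

Set $e_{-1}=0$ and $w_{-1}=0$. Adding these identities along the path yields, for every $v\in\mathcal A^{n-t}$,
$$
|P(xv)-\mu_t(v)|\le\sum_{s=0}^t\rho_s(x_{s+1:t}v)\big(\|e_s\|+\|e_{s-1}\|\big). \tag{A.4}
$$

*Step 4: summation.* The first coordinate of $\psi_{t+1}$ is one, so
$$
\sum_{v:\,v_1=a}\mu_t(v)=\pi_t[a]_1=y_t[a]_1-e_t[a]_1 .
$$
Replacing $y_t[a]_1$ by its positive part cannot increase its distance from $P(xa)\ge0$. Therefore
$$
\sum_a|q_a(x)-P(xa)|\le\sum_v|P(xv)-\mu_t(v)|+\sqrt m\,\|e_t\| .
$$
By (A.2) and (A.4), inequality (3.1) holds with
$$
\nu_t(x)=\sqrt m\,w_t+\sum_{s=0}^t(w_s+w_{s-1})\sum_v\rho_s(x_{s+1:t}v).
$$

It remains to sum $\nu_t$ over $x$. The weight $w_s=\hat Q(x_{1:s})$ depends only on $x_{1:s}$, whereas $\rho_s$ depends only on the later symbols. Summing over $x_{1:s}$ gives $1$ for $w_s$ and at most $m$ for $w_{s-1}$. By (A.3),
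$$
\sum_x\nu_t(x)\le\sqrt m+(t+1)(m+1)\kappa J\le2n\kappa d. \qquad\square
$$

### A.2 Proof of Theorem 3.1

Let $A_t=\sum_{x\in\mathcal A^t}\min\{P(x),\hat Q(x)\}$, so that $A_0=1$ and $A_n=1-\mathrm{TV}(P,\hat Q)$. Put $\Delta(x)=\mathrm{TV}(P(\cdot\mid x),\hat Q(\cdot\mid x))$ if $P(x)>0$, and $\Delta(x)=0$ otherwise. For $P(x)>0$,
$$
\min\{P(xa),\hat Q(xa)\}\ge\min\{P(x),\hat Q(x)\}\,\min\{P(a\mid x),\hat Q(a\mid x)\}.
$$
Summing over $x$ and $a$ gives
$$
A_t-A_{t+1}\le\sum_{x\in\mathcal A^t}\min\{P(x),\hat Q(x)\}\,\Delta(x). \tag{A.5}
$$

Write $D(x)=\sum_a|q_a(x)-P(xa)|$. For nonzero nonnegative vectors $q$ and $p$, the triangle inequality gives
$$
\Big\|\frac q{\|q\|_1}-\frac p{\|p\|_1}\Big\|_1\le\frac{2\|q-p\|_1}{\|p\|_1}.
$$
Hence $\Delta(x)\le\alpha+\min\{1,D(x)/P(x)\}$ whenever $P(x)>0$. This also holds if all $q_a(x)$ vanish, because then $D(x)=P(x)$. Consequently,
$$
\min\{P(x),\hat Q(x)\}\,\Delta(x)\le\alpha\hat Q(x)+\min\{\hat Q(x),D(x)\}\le\alpha\hat Q(x)+\sqrt{\hat Q(x)D(x)} .
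$$

On the event of Proposition 3.1, (A.5), (3.1) and the Cauchy–Schwarz inequality give
$$
\begin{aligned}
A_t-A_{t+1}&\le\alpha+(2\lambda)^{1/4}\Big(\sum_x\hat Q(x)c(x)\Big)^{1/2}\Big(\sum_x\nu_t(x)\Big)^{1/2}\\
&\le\alpha+2n\kappa^{1/2}d^{3/4}(2\lambda)^{1/4}=\frac\varepsilon n,
\end{aligned}
$$
where the last equality uses (2.4). Summing over $t$ proves $\mathrm{TV}(P,\hat Q)\le\varepsilon$.

For the second bound, $\hat Q(x)\ge(\alpha/m)^n$ on $\mathcal A^n$, and $\theta\log\theta\le(\theta-1)(1+\log\theta)$ for $\theta\ge1$. Apply this with $\theta=P(x)/\hat Q(x)$ and drop the terms with $\theta<1$, which are nonpositive. We obtain
$$
\mathrm{KL}(P\,\|\,\hat Q)\le\mathrm{TV}(P,\hat Q)\big(1+n\log(m/\alpha)\big).
$$

Finally, the number of samples is at most $n(U+1)N_0=\tilde O(nd^3/\lambda)$, which is the stated bound. Each sample is used for at most $n$ continuations. Each continuation, including its weights and residuals, requires $O(n)$ linear systems of size $O(nd)$. The cost per sample is thus $O(n^5d^3)$. $\square$

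### A.3 Proof of Theorem 4.1

Let $\psi_t$ consist of the constant and the indicators of all values of the first $\min\{\ell,n-t\}$ future symbols, padded with zeros to length $J=m^\ell+1$. We verify Assumption 3.1 with $\kappa=3\sqrt J/\gamma$.

If $n-t\le\ell$, then $\mathbf\Psi_t'\mu$ lists every entry of $\mu$, so $\|\mu\|_1\le\sqrt J\|\mathbf\Psi_t'\mu\|$.

Suppose that $n-t>\ell$. Let $F_j$ be the law of $X_{t+1:n}$ when the chain is started from $H_{t+1}=j$. By the Markov property, every $\mu\in\mathcal R_t$ has the form $\sum_j\theta_jF_j$. Hence $\|\mu\|_1\le\|\theta\|_1$, and $\mathbf O_{t+1}\theta$ is a subvector of $\mathbf\Psi_t'\mu$.

Put $\sigma=\sum_j\theta_j$. The columns of $\mathbf O_{t+1}$ are probability vectors, so $|\sigma|\le\|\mathbf O_{t+1}\theta\|_1$. For any probability vector $b$, the vector $\theta-\sigma b$ sums to zero and is therefore a multiple of a difference of probability vectors. By (4.1),
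$$
\gamma\|\theta-\sigma b\|_1\le\|\mathbf O_{t+1}\theta\|_1+|\sigma|\le2\|\mathbf O_{t+1}\theta\|_1 .
$$
It follows that
$$
\|\mu\|_1\le\|\theta\|_1\le\frac3\gamma\|\mathbf O_{t+1}\theta\|_1\le\frac{3\sqrt J}\gamma\|\mathbf\Psi_t'\mu\| .
$$
Theorem 3.1 applies with $d=O(m^{\ell+1})$ and $\kappa^2=O(m^\ell/\gamma^2)$. $\square$

### A.4 Proof of Proposition 5.1

Write $\mu=\sum_{j=1}^k\theta_j\bigotimes_iP_{j,i}$. We use induction on $r$, simultaneously for all numbers of coordinates and components. If $r=0$, either hypothesis forces $k\le1$, and then $\|\mu\|_1=|\mu_\emptyset|$.

Let $r\ge1$ and $k\ge1$. For each coordinate $i$, let $W_i$ be a most frequent member of the list $P_{1,i},\dots,P_{k,i}$. It occurs at least $\lceil k/g\rceil$ times. Replacing one factor at a time gives
$$
\bigotimes_iP_{j,i}=\bigotimes_iW_i+\sum_i\Big(\bigotimes_{h<i}W_h\Big)\otimes(P_{j,i}-W_i)\otimes\Big(\bigotimes_{h>i}P_{j,h}\Big).
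$$
Multiplying by $\theta_j$ and summing over $j$, we obtain
$$
\|\mu\|_1\le|\mu_\emptyset|+\sum_i\sum_{a\in\mathcal A}\|\mu^{i,a}\|_1,\qquad
\mu^{i,a}=\sum_j\theta_j\big(P_{j,i}(a)-W_i(a)\big)\bigotimes_{h>i}P_{j,h}.
$$
The components with $P_{j,i}=W_i$ disappear from $\mu^{i,a}$. At most $\min\{k-1,\,k(1-1/g)\}$ components remain, so the induction hypothesis applies to $\mu^{i,a}$ with $r-1$.

For a set $I$ of coordinates greater than $i$,
$$
\mu^{i,a}_I(\cdot)=\mu_{\{i\}\cup I}(a,\cdot)-W_i(a)\mu_I(\cdot).
$$
Taking a marginal does not increase the $\ell_1$ norm, and hence $\sum_a\|\mu^{i,a}_I\|_1\le2\|\mu_{\{i\}\cup I}\|_1$. Every nonempty set is uniquely of the form $\{i\}\cup I$ with $i$ its smallest element. Therefore
$$
\|\mu\|_1\le|\mu_\emptyset|+2^{r-1}\cdot2\sum_{1\le|I|\le r}\|\mu_I\|_1\le2^r\sum_{|I|\le r}\|\mu_I\|_1. \qquad\square
$$

### A.5 Proof of Theorem 5.1

Let $\psi_t$ list the indicators $\mathbf 1\{v_I=\eta\}$ for all sets $I$ of at most $r$ future coordinates and all $\eta\in\mathcal A^I$. The empty set supplies the constant. After padding, we may take $J=(1+nm)^r$.

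Every $\mu\in\mathcal R_t$ is a linear combination of the $k$ product distributions $\bigotimes_{i>t}P_{j,i}$. The stated $r$ satisfies $k\le r+1$ or $k(1-1/g)^r\le ke^{-r/g}\le1$. Proposition 5.1 thus gives
$$
\|\mu\|_1\le2^r\|\mathbf\Psi_t'\mu\|_1\le2^r\sqrt J\,\|\mathbf\Psi_t'\mu\| .
$$
Assumption 3.1 holds with $\kappa=2^r\sqrt J$, and Theorem 3.1 proves the claim. Part (i) follows from $r\le k-1$. Part (ii) follows by taking $m=2$ and $g=3$. $\square$
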